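\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{eg}[equation]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
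\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\cspan}{\overline{span}}

\begin{document}
\title{The index problem for the Jiang--Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite Watatani indices of the irreducible unital endomorphisms of the Jiang--Su algebra $\mathcal{Z}$. They form the set $\{1,3\}\cup[4,\infty)$. All of these values therefore occur for every unital simple $\mathcal{Z}$-stable C*-algebra. The main tool is a Cuntz--Pimsner construction that imposes a prescribed relation on K-theory, retains a trace, and inverts no integer. It also produces outer actions on $\mathcal{Z}$ of the representation categories of $\mathrm{SU}_q(N)$, for all $N\geq2$ and $0<q\leq1$, and of all free orthogonal quantum groups.
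\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Jones \cite{Jon} showed that the index of a subfactor is either at least $4$ or of the form $4\cos^2\frac{\pi}{k}$. He asked which values occur for irreducible subfactors of the hyperfinite II$_1$ factor; see \cite{Pop} for the history of this problem. Watatani's index \cite{Wat} allows one to ask the same question about a unital simple C*-algebra $A$. A unital $*$-endomorphism $\iota$ with $\iota(A)'\cap A=\bC1$ admits at most one conditional expectation $A\to\iota(A)$ of finite index. We denote the set of indices of such expectations by $\cI(A)$.

The natural counterparts of the hyperfinite factor are the classifiable C*-algebras: the simple separable nuclear algebras that satisfy the UCT and absorb the Jiang--Su algebra $\cZ$ \cite{JS}. In the purely infinite case, Kitamura \cite{Kit1} developed a general method for constructing outer actions of unitary tensor categories. He deduced that $[4,\infty)\subset\cI(A)$ for every unital Kirchberg algebra $A$.

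The decisive case is $\cZ$ itself, because $\cI(\cZ)\subset\cI(A)$ for every unital simple $\cZ$-stable $A$. It is also a very constrained case. The algebra $\cZ$ has a unique trace and $\K_0(\cZ)=\bZ$, and it has no anomalous group actions \cite{EGP,Izu}. The first actions on $\cZ$ that do not come from groups or their duals were found recently by Kitamura \cite{Kit2}. They come from finite quantum groups and from certain free quantum groups of Kac type, so all the dimensions involved are integers. One might expect integrality to be forced, since a bimodule of finite index over $\cZ$ is free of finite rank on either side. Our main result shows that it is not, and solves the index problem for $\cZ$ completely.

\begin{thm}[Theorem~\ref{thm:large}, Proposition~\ref{prop:small}, Theorem~\ref{thm:three}]\label{main:1}
We have
\[
\cI(\cZ)=\{1,3\}\cup[4,\infty),
\]
and every value in $[4,\infty)$ is attained with the Temperley--Lieb--Jones standard invariant. Consequently, $\{1,3\}\cup[4,\infty)\subset\cI(A)$ for every unital simple $\cZ$-stable C*-algebra $A$.
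\end{thm}

Thus $\{1,3\}\cup[4,\infty)$ is exactly the set of indices shared by all unital classifiable C*-algebras. The theorem contains \cite[Theorem 1.2 (2)]{Kit1}, and it also applies to UHF algebras and irrational rotation algebras.

Non-integer values are possible because the unique conditional expectation need not preserve the unique trace. For the same reason, our inclusions of index greater than $4$ become reducible in the tracial representation (Remark~\ref{rem:weak}). We therefore do not settle Jones's original problem for the hyperfinite factor.

The construction applies to categories of higher rank as well. An action of a unitary tensor category $\cC$ on $\cZ$ induces, through $\K_0(\cZ)$, a ring homomorphism $\bZ[\cC]\to\bZ$ that is positive on non-zero objects. We call such a homomorphism an \emph{integral dimension function}. It need not agree with the intrinsic dimension. For the following categories, it is all that is needed.

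\begin{thm}[Theorem~\ref{thm:action}, Examples~\ref{eg:low} and~\ref{eg:SUN}]\label{main:2}
Suppose that $\bZ[\cC]$ is the polynomial ring on the classes of objects $X_1,\dots,X_r$, and that there are unitaries $X_i\otimes X_j\to X_j\otimes X_i$ for $i<j$ satisfying the Yang--Baxter equation. Then every integral dimension function of $\cC$ is induced by an outer $\cC$-action on $\cZ$.

In particular, $\Rep\SU_q(N)$ for $N\geq2$ and $0<q\leq1$, and the representation category of any free orthogonal quantum group, act outerly on every simple $\cZ$-stable C*-algebra.
\end{thm}

For $N\geq3$ and $q<1$, the category $\Rep\SU_q(N)$ has property (T) \cite{Ara,PV}.

We now describe the method. As in \cite{Kit1}, we start from the regular action on $c_0(\Irr\cC)$, whose $\K_0$-group is $\bZ[\cC]$. The aim is to impose a relation $[X]=n$. The Doplicher--Roberts algebra \cite{DR} imposes $[X]=1$ and has no trace in our examples. A trace can be restored by balancing $X$ against the shift on $\bM_{n^\infty}$, but this makes $n$ invertible on K-theory, so the result cannot be $\cZ$.

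We replace the shift by a correspondence built from a Hilbert $\cZ$-module $\cH$ of dimension $1/n$. This module is not finitely generated, and it satisfies
\[
\cH^{\oplus(n+1)}\cong\cH\oplus\cZ.
\]
The isomorphism produces an extension $J$ of the Cuntz algebra $\cO_{n+1}$ by $\cK(\cH)$. The ideal carries the trace, and the map $\K_0(\cK(\cH))\to\K_0(J)$ is multiplication by $n$ on $\bZ$. The resulting correspondence is not proper, so Kitamura's simplicity criterion \cite[Theorem 2.3]{Kit1} applies. The purely infinite quotient of $J$, which the trace does not see, detects outerness.

Several ingredients have well-known precedents. Stably finite algebras were obtained from Cuntz algebras by Kishimoto and Kumjian \cite{KK}, and our treatment of traces follows Laca and Neshveyev \cite{LN}. The algebra $\cK(\cH)$ has continuous scale in the sense of Lin \cite{Lin}. The example of index $3$ is modelled on the generalized dimension drop algebras of R{\o}rdam and Winter \cite{RW}.

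Section~\ref{sec:pimsner} contains the C*-algebraic construction and involves no tensor categories. Section~\ref{sec:equiv} adds equivariance and proves outerness. Theorem~\ref{main:2} is proved in Section~\ref{sec:actions}, and Theorem~\ref{main:1} in Section~\ref{sec:index}.

\section{Pimsner algebras with traces}\label{sec:pimsner}

\subsection{Conventions}
Coefficient algebras are separable, Hilbert modules are countably generated, and ideals are closed. Tensor products of C*-algebras are minimal, and $\boxtimes$ denotes the exterior product of Hilbert modules. A correspondence $(E,\phi)$ over $A$ is \emph{proper} if $\phi(A)\subset\cK(E)$. We call it \emph{minimal} if $0$ and $A$ are the only ideals $I$ with $\bra E,\phi(I)E\ket\subset I$. A faithful minimal correspondence is full.

Let $E$ be non-degenerate and faithful. Put $I_E:=\phi^{-1}(\cK(E))$ and $\cF_E:=\bigoplus_{k\geq0}E^{\otimes k}$. The creation operators $T_\xi$, for $\xi\in E^{\otimes k}$ and $k\geq0$, generate the Toeplitz--Pimsner algebra $\cT_E$. Their images in $\cO_E:=\cT_E/\cK(\cF_EI_E)$ are denoted by $S_\xi$. We use the following results.
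\begin{itemize}
\item[(P1)] If $E$ is minimal and not proper, then $\cO_E$ is simple \cite[Theorem 2.3]{Kit1}.
\item[(P2)] If $A$ is nuclear and both $A$ and $I_E$ satisfy the UCT, then $\cO_E$ is nuclear and satisfies the UCT. There is a six-term exact sequence
\[
\cdots\to\K_*(I_E)\xrightarrow{\ \mathrm{incl}_*-[E]\ }\K_*(A)\to\K_*(\cO_E)\to\K_{*+1}(I_E)\to\cdots,
\]
in which the second map is induced by the inclusion \cite{Pim}, \cite[Sections 7 and 8]{Kat}.
\end{itemize}

A \emph{trace} means a densely defined lower semicontinuous tracial weight. Our algebras have increasing approximate units of projections, so a trace amounts to a compatible family of bounded traces on the corresponding corners. Let $\sigma$ be a trace on $A$, and let $M$ be a Hilbert $A$-module with a frame $(\xi_j)$. Put
\[
\Tr^M_\sigma(T):=\sum_j\sigma(\bra\xi_j,T\xi_j\ket)\qquad(T\in\cL(M)_+).
\]
Interchanging a double sum shows that this does not depend on the frame, and that $\Tr^M_\sigma(T^*T)=\Tr^{M'}_\sigma(TT^*)$ for $T\in\cL(M,M')$; compare \cite[Section 1]{LN}. For a correspondence $E$ we write $\sigma^E:=\Tr_\sigma^E\circ\phi$. Tensor products of frames are frames, and hence
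\begin{equation}\label{eq:stages}
\sigma^E=\sigma\quad\Longrightarrow\quad\Tr_\sigma^{M\otimes_AE}(T\otimes1)=\Tr^M_\sigma(T).
\end{equation}

Let $\tau_\cZ$ be the tracial state of $\cZ$. For a Hilbert $\cZ$-module $\cH$ we write $\Tr^\cH:=\Tr^\cH_{\tau_\cZ}$ and $\dim\cH:=\Tr^\cH(1)$. Two facts about $\cZ$ are needed.
\begin{itemize}
\item[(Z1)] Finitely generated projective Hilbert $\cZ$-modules are free. For each $0<t<\infty$ there is, up to unitary equivalence, exactly one Hilbert $\cZ$-module $\cH_t$ with $\dim\cH_t=t$ and $1\notin\cK(\cH_t)$. Indeed, the Cuntz semigroup of $\cZ$ is $\bZ_{\geq0}\sqcup(0,\infty]$ \cite{BPT}, and it classifies Hilbert modules because $\cZ$ has stable rank one \cite{CEI}.
\item[(Z2)] Let $B$ be unital, simple, separable and nuclear, with the UCT and a unique tracial state. If $(\K_0(B),[1],\K_1(B))\cong(\bZ,1,0)$, then $B\otimes\cZ\cong\cZ$. This is a case of the classification theorem; see \cite{TWW,CGSTW}.
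\end{itemize}

\subsection{Correspondences from Hilbert modules over the Jiang--Su algebra}
Write $\cZ_\infty:=\bigotimes_{m\geq1}\cZ$, and let $\tau_\infty$ be its unique tracial state. We identify $\cZ\otimes\cZ_\infty$ with $\cZ_\infty$ by relabelling the factors in order.

\begin{df}\label{df:F}
Let $P$ be a unital nuclear C*-algebra, $\cH$ a non-zero Hilbert $\cZ$-module of finite dimension, and $\psi\colon P\to\cL(\cH)$ a unital injective $*$-homomorphism. Put $P_\infty:=P\otimes\cZ_\infty$. We regard
\[
F_\psi:=P\boxtimes\cH\boxtimes\cZ_\infty
\]
as a Hilbert module over $P\otimes\cZ\otimes\cZ_\infty=P_\infty$, with left action $\phi(a\otimes z):=1\otimes\psi(a)\otimes z$.
\end{df}

This correspondence is non-degenerate and faithful. Every ideal of $P_\infty$ is the tensor product of an ideal of $P$ with $\cZ_\infty$. A frame $(\xi_j)$ of $\cH$ gives the frame $(1\otimes\xi_j\otimes1)$ of $F_\psi$. From these observations we obtain
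\begin{align}
I_{F_\psi}&=\psi^{-1}(\cK(\cH))\otimes\cZ_\infty,\label{eq:Fideal}\\
\cspan\bra F_\psi,\phi(I)F_\psi\ket&=P_\infty&&\text{for every ideal $I\neq0$ of $P_\infty$},\label{eq:Ffull}\\
\sigma^{F_\psi}&=(\Tr^\cH\circ\psi)\otimes\tau_\infty&&\text{for every tracial state $\sigma$ on $P_\infty$}.\label{eq:Ftrace}
\end{align}

\begin{lem}\label{lem:traces}
Let $D$ have an increasing approximate unit of projections, and let $L$ be a non-degenerate faithful correspondence over $D$. Put $A:=D\otimes P_\infty$ and $E:=L\boxtimes F_\psi$.
\begin{enumerate}
\item Every trace $\sigma$ on $A$ with $\sigma^E=\sigma$ extends to a trace on $\cO_E$.
\item A trace $\omega$ on $\cO_E$ is determined by $\omega|_A$, and $(\omega|_A)^E\leq\omega|_A$.
\end{enumerate}
\end{lem}

\begin{proof}
Throughout, $q\in D\otimes1$ is a member of the approximate unit.

(1) Let $p_m$ be the projection of $\cF_E$ onto $E^{\otimes m}$. By \eqref{eq:stages}, the formula
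\[
\omega_m(x):=\Tr_\sigma^{E^{\otimes m}}(p_mxp_m)
\]
defines a positive functional of norm $\sigma(q)$ on $q\cT_Eq$. Let $x=qT_\xi T_\eta^*q$ with $\xi\in E^{\otimes k}$ and $\eta\in E^{\otimes l}$. If $k\neq l$, then $\omega_m(x)=0$. If $k=l\leq m$, then $\omega_m(x)=\sigma(\bra q\eta,q\xi\ket)$, again by \eqref{eq:stages}. Hence $\omega_m$ converges pointwise to a positive functional $\omega$ that extends $\sigma|_{qAq}$.

Suppose that $x,y\in q\cT_Eq$ are homogeneous of degrees $d,d'$. If $d+d'\neq0$, then $\omega(xy)=0=\omega(yx)$. Otherwise $\omega_m(xy)=\omega_{m-d}(yx)$ for large $m$. Thus $\omega$ is tracial. It vanishes on compact operators $x$, because $\|p_mxp_m\|\to0$ for these. So it descends to $q\cO_Eq$. The traces obtained for different $q$ are compatible.

(2) The inequality follows from the trace property and from $\sum_{j\leq k}S_{\xi_j}S_{\xi_j}^*\leq1$ for a frame $(\xi_j)$ of $E$.

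By density, $\omega$ is determined by the numbers $\omega(S_\xi S_\eta^*)=\omega(S_\eta^*S_\xi)$, where $\xi=q\xi q$ and $\eta=q\eta q$ for some $q$. The element $S_\eta^*S_\xi$ either belongs to $A$, or equals $S_\zeta$ or $S_\zeta^*$ for some $\zeta=q\zeta q\in E^{\otimes d}$ with $d\geq1$. It remains to show that $\omega(S_\zeta)=0$ for such $\zeta$.

Choose a non-scalar unitary $u\in\cZ$, so that $c:=|\tau_\cZ(u)|^2<1$. Let $u_m$ be the copy of $u$ in the $m$-th factor of $\cZ_\infty$, viewed as a multiplier of $A$. It commutes with $q$. The left action on $F_\psi$ moves the $m$-th factor to the $(m+1)$-th, so $\|u_mS_\zeta-S_\zeta u_{m+d}\|\to0$. Therefore
\[
\omega(S_\zeta)=\lim_m\omega(u_mS_\zeta u_m^*)=\lim_m\omega(S_\zeta u_{m+d}u_m^*).
\]
The restriction of $\omega$ to $q\otimes\cZ_\infty$ is a multiple of $\tau_\infty$. Hence the vectors $q(u_{m+d}u_m^*-c)$ in the GNS space of $\omega|_{q\cO_Eq}$ are bounded, and two of them are orthogonal whenever their indices differ by more than $d$. They tend weakly to $0$. We conclude that $\omega(S_\zeta)=c\,\omega(S_\zeta)$, so $\omega(S_\zeta)=0$.
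\end{proof}

The next consequence is needed only for the index $3$.

\begin{lem}\label{lem:toeplitz}
Suppose that $P$ satisfies the UCT, $\psi^{-1}(\cK(\cH))=0$, and $\dim\cH=1$. Then $\cO_{F_\psi}$ is simple and nuclear, satisfies the UCT, and has a unique tracial state. The inclusion $P\subset\cO_{F_\psi}$ is an isomorphism on K-theory.
\end{lem}

\begin{proof}
We have $I_{F_\psi}=0$ by \eqref{eq:Fideal}, and $F_\psi$ is minimal by \eqref{eq:Ffull}. So (P1) and (P2) give everything except the claim about traces. By \eqref{eq:Ftrace}, the tracial state $\sigma_0:=(\Tr^\cH\circ\psi)\otimes\tau_\infty$ equals $\sigma^{F_\psi}$ for every tracial state $\sigma$ on $P_\infty$. In particular it extends to $\cO_{F_\psi}$. By Lemma~\ref{lem:traces} (2), the restriction of any tracial state of $\cO_{F_\psi}$ dominates $\sigma_0$, hence equals it, and determines the tracial state.
\end{proof}

\subsection{Imposing a relation on K-theory}

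\begin{lem}\label{lem:J}
Let $n\geq1$ be an integer and $\cH:=\cH_{1/n}$. There is a unital separable C*-algebra $J$ with $\cK(\cH)\subset J\subset\cL(\cH)$ and the following properties.
\begin{enumerate}
\item $J/\cK(\cH)\cong\cO_{n+1}$. In particular, $J$ is nuclear and satisfies the UCT.
\item $\K_1(J)=0$, and $\K_0(J)$ is infinite cyclic with generator $[1]$. The generator of $\K_0(\cK(\cH))\cong\K_0(\cZ)$ corresponding to $[1_\cZ]$ is mapped to $n[1]$.
\item $n\Tr^\cH$ is the unique tracial state of $J$.
\end{enumerate}
\end{lem}

\begin{proof}
By (Z1) there is a unitary $W\colon\cH^{\oplus(n+1)}\to\cH\oplus\cZ$. Let $s=(s_1,\dots,s_{n+1})\colon\cH^{\oplus(n+1)}\to\cH$ be its first component. Then $ss^*=1$. The projection $e:=1-s^*s$ has range isomorphic to $\cZ$, so it lies in $\bM_{n+1}(\cK(\cH))$. Let $J$ be generated by $\cK(\cH)$ and the $s_i$. The quotient $J/\cK(\cH)$ is non-zero, and the images of the $s_i$ satisfy the Cuntz relations. This proves (1).

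The six-term sequence gives $\K_1(J)=0$ and an extension $0\to\bZ[e]\to\K_0(J)\to\bZ/n\bZ\to0$, in which $[1]$ maps to a generator. The partial isometry $s$ shows that $[e]=(n+1)[1]-[1]=n[1]$. This proves (2).

The functional $n\Tr^\cH$ is a tracial state, and it is the canonical extension of its restriction to $\cK(\cH)$. Any tracial state $\sigma$ on $J$ agrees on $\cK(\cH)$ with $c\Tr^\cH$ for some $c\geq0$, since $\cK(\cH)$ is Morita equivalent to $\cZ$. Then $\sigma-c\Tr^\cH$ is a positive tracial functional that factors through $\cO_{n+1}$, so it vanishes.
\end{proof}

\begin{df}\label{df:step}
Let $D\neq0$ be a nuclear C*-algebra with the UCT and an increasing approximate unit of projections. Let $L$ be a proper non-degenerate faithful correspondence over $D$, and let $n\geq1$. Take $J$ from Lemma~\ref{lem:J}, and let $F$ be the correspondence over $J_\infty$ associated with the inclusion $J\subset\cL(\cH_{1/n})$. We put
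\[
A:=D\otimes J_\infty,\qquad E:=L\boxtimes F,\qquad\cO(D,L,n):=\cO_E.
\]
We regard $D=D\otimes1$ as a non-degenerate subalgebra of $\cO(D,L,n)$.
\end{df}

By \eqref{eq:Fideal}, $I_F=\cK(\cH_{1/n})\otimes\cZ_\infty$. This is a simple essential ideal of $J_\infty$, and the quotient $Q:=\cO_{n+1}\otimes\cZ_\infty$ is unital and simple. Since $L$ is proper and the map $D\otimes Q\to\cK(L)\otimes(\cL(F)/\cK(F))$ is injective, we have
\begin{equation}\label{eq:IE}
I_E=D\otimes I_F,\qquad A/I_E=D\otimes Q.
\end{equation}
In particular, $E$ is not proper. We write $L_*$ for the endomorphism of $\K_*(D)$ induced by $L$.

\begin{prop}\label{prop:step}
The algebra $\cO:=\cO(D,L,n)$ is nuclear and satisfies the UCT. It has the following properties.
\begin{enumerate}
\item If $L$ is minimal, then $\cO$ is simple.
\item If $\K_1(D)=0$ and $n-L_*$ is injective on $\K_0(D)$, then $\K_1(\cO)=0$, and the inclusion $D\subset\cO$ identifies $\K_0(\cO)$ with the cokernel of $n-L_*$.
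\item A trace on $\cO$ is determined by its restriction to $D$. Every trace $\tau$ on $D$ with $\tau^L=n\tau$ extends to $\cO$.
\end{enumerate}
\end{prop}

\begin{proof}
Nuclearity and the UCT follow from (P2) and \eqref{eq:IE}.

(1) Let $I\neq0$ be an ideal of $A$ with $\bra E,\phi(I)E\ket\subset I$. The ideal $D\otimes I_F$ is essential in $A$, and $I_F$ is simple and nuclear. Hence $I\cap(D\otimes I_F)=I'\otimes I_F$ for a non-zero ideal $I'$ of $D$. By \eqref{eq:Ffull},
\[
I\supset\cspan\bra L,I'L\ket\otimes J_\infty.
\]
Intersecting with $D\otimes I_F$ gives $\bra L,I'L\ket\subset I'$, so $I'=D$. As $L$ is full, the displayed inclusion now gives $I=A$. Thus $E$ is minimal, and (P1) applies.

(2) By Lemma~\ref{lem:J} and the UCT, the classes $[e\otimes1]$ and $[1]$ give $\KK$-equivalences of $\bC$ with $I_F$ and with $J_\infty$. Under these equivalences, the inclusion $I_F\subset J_\infty$ becomes $n\in\KK(\bC,\bC)$. The range of $e\otimes1$ on $F^{\oplus(n+1)}$ is $J\boxtimes\cZ\boxtimes\cZ_\infty=J_\infty$. So the class of $F$ in $\KK(I_F,J_\infty)$ becomes $1$. The map $\mathrm{incl}_*-[E]$ in (P2) is therefore $n-L_*$ on $\K_*(D)$, and the claim follows.

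(3) The algebra $J_\infty$ has a unique tracial state $\tau_J$, so every trace on $A$ has the form $\tau\otimes\tau_J$. Together with Lemma~\ref{lem:traces} (2), this gives the first assertion. By \eqref{eq:Ftrace} and Lemma~\ref{lem:J} (3), $\tau_J^F=n^{-1}\tau_J$. If $\tau^L=n\tau$, then
\[
(\tau\otimes\tau_J)^E=\tau^L\otimes\tau_J^F=\tau\otimes\tau_J,
\]
and Lemma~\ref{lem:traces} (1) applies.
\end{proof}

We will recognize $\cZ$ by the following criterion. Here $e_s\in c_0(S)$ is the minimal projection at $s\in S$.

\begin{lem}\label{lem:recognize}
Let $B$ be simple, separable and nuclear with the UCT, and let $c_0(S)\subset B$ be a non-degenerate subalgebra. Suppose that $\K_1(B)=0$, and that $\K_0(B)$ is infinite cyclic with generator $[e_s]$. Suppose also that $B$ has a non-zero trace, and that traces on $B$ are determined by their restrictions to $c_0(S)$. Then $e_sBe_s\otimes\cZ\cong\cZ$.
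\end{lem}

\begin{proof}
Each $[e_t]$ is an integer multiple of $[e_s]$. So a trace on $B$ is determined by its value at $e_s$, and the full corner $e_sBe_s$ has exactly one tracial state. Now apply (Z2).
\end{proof}

\section{Equivariance and outerness}\label{sec:equiv}

We follow the terminology of \cite[Sections 3 and 4]{Kit1}. An action of a unitary tensor category $\cC$ on $A$ is a unitary tensor functor $\alpha$ from $\cC$ to the non-degenerate correspondences over $A$. It is \emph{outer} if the functor is full. Each $\alpha(\pi)$ is automatically proper. Actions and their outerness pass through Morita equivalences. Outerness is also preserved by tensoring with a simple C*-algebra \cite[Lemma 4.11]{Kit1}.

It is convenient to allow actions of monoidal $*$-categories $\cD$ that need not be rigid. In that case we require each $\alpha(\pi)$ to be proper. A non-degenerate correspondence $L$ is \emph{equivariant} if it is equipped with natural bimodule unitaries $v_\pi\colon\alpha(\pi)\otimes L\to L\otimes\alpha(\pi)$ that are compatible with tensor products in $\cD$.

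The next lemma is the Cuntz--Pimsner version of \cite[Lemma 3.2, Theorem 3.3]{Kit1}. It is also an instance of the functoriality proved in \cite{MS}. We include the construction because its formula is used afterwards.

\begin{lem}\label{lem:equiv}
In the setting of Definition~\ref{df:step}, let $\alpha$ be an action of $\cD$ on $D$, and let $L$ be equivariant. Then $\alpha'(\pi):=\alpha(\pi)\otimes_D\cO$ defines an action of $\cD$ on $\cO=\cO(D,L,n)$. The left action of $\cO$ on $\alpha'(\pi)$ extends that of $D$.
\end{lem}

\begin{proof}
Put $M:=\alpha(\pi)\boxtimes J_\infty$, so that $\alpha'(\pi)=M\otimes_A\cO$. The unitary $v_\pi$ gives a bimodule unitary $v\colon M\otimes E\to E\otimes M$. Since $M$ is proper, $v^*T_\xi\in\cK(M,M\otimes E)$ for $\xi\in E$. The maps $m\mapsto m\otimes1$ and $m\otimes\eta\mapsto m\otimes S_\eta$ preserve inner products. They send compact operators between the modules $M$ and $M\otimes E$ to compact operators on $M\otimes_A\cO$, compatibly with products and adjoints.

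Let $t(\xi)$ be the image of $v^*T_\xi$. Together with the left action of $A$, the map $t$ is a Toeplitz representation of $E$. For $a\in I_E$, the associated representation of $\cK(E)$ sends $\phi(a)$ to the image of
\[
v^*(\phi(a)\otimes1_M)v=\phi_M(a)\otimes1_E\in\cK(M\otimes E).
\]
By \eqref{eq:IE}, $\phi_M(a)$ is a limit of sums of operators $\theta_{mb,m'}$ with $b\in I_E$. We have $\theta_{mb,m'}\otimes1_E=T_m\phi(b)T_{m'}^*$, and covariance in $\cO$ shows that its image is $\theta_{mb,m'}\otimes1_\cO$. So the image of $\phi_M(a)\otimes1_E$ is $\phi_M(a)\otimes1_\cO$. Thus $t$ is covariant, and it defines a proper non-degenerate left action of $\cO$.

The formula for $t$ shows that a bimodule map commuting with the unitaries $v$ induces an $\cO$-bimodule map. It also shows that the canonical unitary
\[
(M\otimes_A\cO)\otimes_\cO(M'\otimes_A\cO)\to(M\otimes_AM')\otimes_A\cO
\]
is left $\cO$-linear when $M\otimes_AM'$ carries the unitary $(v\otimes1)(1\otimes v')$. Hence the morphisms and the tensor structure of $\alpha$ induce those of $\alpha'$, and the coherence identities are inherited.
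\end{proof}

\begin{prop}\label{prop:outer}
In Lemma~\ref{lem:equiv}, let $\cD=\cC$ be a unitary tensor category, and suppose that $\cO$ is simple. Then $\alpha'$ is outer in each of the following cases.
\begin{enumerate}
\item There is a non-zero projection $p\in D$ with $p\,\alpha(\pi)p=0$ for all $\one\neq\pi\in\Irr\cC$.
\item The action $\alpha$ is outer.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\cO$ is simple, its central multipliers are scalars. By Frobenius reciprocity, it suffices to show that every adjointable bimodule map $f\colon\cO\to\alpha'(\pi)$ vanishes when $\one\neq\pi\in\Irr\cC$. We have $f^*f=c1$ for some $c\geq0$.

Consider the Hilbert $A/I_E$-module
\[
\mathfrak F:=\bigoplus_{k\geq0}E^{\otimes k}\otimes_A(A/I_E).
\]
The ideal $\cK(\cF_EI_E)$ acts on it as zero, so $\cO$ acts on $\mathfrak F$. With $M$ and $v$ as in the preceding proof, $f$ induces a left $\cO$-linear map
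\[
f\otimes1\colon\mathfrak F\to\alpha'(\pi)\otimes_\cO\mathfrak F=M\otimes_A\mathfrak F.
\]
On the target, $S_\xi$ acts by $v^*T_\xi\otimes1$. As $v$ is unitary, the ranges of these operators span a dense subspace of the sum of the summands with $k\geq1$. The common kernel of the $S_\xi^*$ is therefore the summand with $k=0$. The same is true in $\mathfrak F$. By \eqref{eq:IE}, $f\otimes1$ restricts to an adjointable $(D\otimes Q)$-bimodule map
\[
f_0\colon D\otimes Q\to\alpha(\pi)\boxtimes Q,\qquad f_0^*f_0=c1.
\]
In case (1), $f_0(p\otimes1)$ belongs to $p\,\alpha(\pi)p\boxtimes Q=0$. In case (2), $f_0=0$ by \cite[Lemma 4.11 (2)]{Kit1}, because $Q$ is simple. In both cases $c=0$.
\end{proof}

\section{Actions on the Jiang--Su algebra}\label{sec:actions}

Let $\cC$ be a unitary tensor category with $\Irr\cC$ countable. We use the commuting actions $\rho$ of $\cC$ and $\lambda$ of $\cC^{\mathrm{rev}}$ on $c_0(\Irr\cC)$ from \cite[Remark 4.15]{Kit1}. They are given by
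\[
e_Y\rho(\pi)e_W=\Hom(W,Y\otimes\pi),\qquad e_Y\lambda(\pi)e_W=\Hom(W,\pi\otimes Y).
\]
On $\K_0(c_0(\Irr\cC))=\bZ[\cC]$ they induce right and left multiplication by $[\pi]$.

\begin{df}\label{df:commuting}
Objects $X_1,\dots,X_r\in\cC$ form a \emph{commuting family} if there are unitaries $c_{ij}\colon X_i\otimes X_j\to X_j\otimes X_i$ for $i<j$ such that, whenever $i<j<k$,
\[
(c_{jk}\otimes1)(1\otimes c_{ik})(c_{ij}\otimes1)=(1\otimes c_{ij})(c_{ik}\otimes1)(1\otimes c_{jk}).
\]
Associators are suppressed, and no naturality is required of the $c_{ij}$.
\end{df}

Let $\cV$ be the symmetric tensor category of finite-dimensional Hilbert spaces graded by $\bZ_{\geq0}^r$. By \cite[Theorem 2.1]{FS}, a commuting family defines a product system over $\bZ_{\geq0}^r$ in $\cC$. Extending it additively gives a unitary tensor functor $\Phi\colon\cV\to\cC$ that sends the $i$-th generator to $X_i$.

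\begin{thm}\label{thm:action}
Suppose that $\bZ[\cC]$ is the polynomial ring on the classes of a commuting family $X_1,\dots,X_r$, with $r\geq1$. For every integral dimension function $\chi$, there is an outer $\cC$-action on $\cZ$ in which each $\pi$ acts on $\K_0(\cZ)$ by $\chi(\pi)$. If such a $\chi$ exists, then $\cC$ acts outerly on every simple $\cZ$-stable C*-algebra.
\end{thm}

\begin{proof}
Choose $V_1,\dots,V_r\in\cV$ with $\Phi(V_1)=X_1\oplus\dots\oplus X_r$ and $\Phi(V_i)=X_i$ for $i\geq2$. Put $y_i:=[\Phi(V_i)]$ and $n_i:=\chi(y_i)\geq1$. Then $\bZ[\cC]=\bZ[y_1,\dots,y_r]$.

Since $\cV$ is symmetric, $\Phi$ is also a tensor functor into $\cC^{\mathrm{rev}}$. So $\cD:=\cC\times\cV$ acts on $D_0:=c_0(\Irr\cC)$ by
\[
\alpha_0(\pi,V):=\rho(\pi)\otimes\lambda(\Phi(V)).
\]
For any action $\alpha$ of $\cD$, the symmetry of $\cV$ makes each $\alpha(\one,V)$ a $\cD$-equivariant correspondence. We define recursively
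\[
L_i:=\alpha_{i-1}(\one,V_i),\qquad D_i:=\cO(D_{i-1},L_i,n_i),
\]
and let $\alpha_i$ be the $\cD$-action on $D_i$ from Lemma~\ref{lem:equiv}. The faithfulness of $L_i$, which this definition requires, is checked in the next paragraph. We have $\alpha_i(\pi,V)=\alpha_0(\pi,V)\otimes_{D_0}D_i$. Hence the map $\K_0(D_0)\to\K_0(D_i)$ intertwines the endomorphisms induced by $\alpha_0$ and $\alpha_i$.

\emph{Simplicity and outerness.}
The correspondence $L_1=\lambda(\Phi(V_1))$ is faithful. Every irreducible object occurs in a monomial in the $X_i$, since its class is a polynomial in the $[X_i]$. It therefore occurs in a tensor power of $\Phi(V_1)$. Given $Y,W\in\Irr\cC$, apply this to an irreducible summand of $W\otimes\overline Y$. We find that $W$ occurs in $\Phi(V_1)^{\otimes k}\otimes Y$ for some $k$. Thus $L_1$ is minimal, and $D_1$ is simple by Proposition~\ref{prop:step} (1). If $D_{i-1}$ is simple, then the non-zero correspondence $L_i$ is faithful and minimal, so $D_i$ is defined and simple.

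The $\cC$-action on $D_1$ is outer by Proposition~\ref{prop:outer} (1), applied with $p=e_\one$. Case (2) of that proposition then gives outerness on $D_2,\dots,D_r$.

\emph{K-theory.}
We claim that $\K_1(D_i)=0$, and that the inclusion of $D_0$ induces an isomorphism
\[
\K_0(D_i)\cong\bZ[y_1,\dots,y_r]/(n_1-y_1,\dots,n_i-y_i).
\]
If this holds for $i-1$, then $n_i-(L_i)_*$ is multiplication by $n_i-y_i$ on the integral domain $\bZ[y_i,\dots,y_r]$. It is injective, so Proposition~\ref{prop:step} (2) gives the claim for $i$. In particular, $\K_0(D_r)$ is infinite cyclic with generator $[e_\one]$, and $\pi$ acts on it by $\chi(\pi)$.

\emph{Traces.}
By Proposition~\ref{prop:step} (3), a trace on any $D_i$ is determined by its restriction to $D_0$. Define a trace $\tau_0$ on $D_0$ by $\tau_0(e_Y):=\chi(Y)$. Suppose that it extends to a trace $\tau_{i-1}$ on $D_{i-1}$. Since $L_i$ is proper, $\tau_{i-1}^{L_i}$ is again a trace. Its value at $e_Y$ is the pairing of $\tau_{i-1}$ with $(L_i)_*[e_Y]=y_i[Y]$, which is $n_i\chi(Y)$. Thus $\tau_{i-1}^{L_i}$ and $n_i\tau_{i-1}$ agree on $D_0$, and so they are equal. By Proposition~\ref{prop:step} (3), $\tau_{i-1}$ extends to $D_i$. It follows that $D_r$ has a non-zero trace.

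Lemma~\ref{lem:recognize} now gives $e_\one D_re_\one\otimes\cZ\cong\cZ$. Transferring the action to the corner and tensoring with $\cZ$ proves the first assertion. For the second, tensor with the given algebra.
\end{proof}

In the examples below, the dimension of the underlying Hilbert space of a representation is an integral dimension function.

\begin{eg}\label{eg:low}
For $r\leq2$ the Yang--Baxter equation is vacuous, and a unitary $c_{12}$ exists because $\bZ[\cC]$ is commutative. The case $r=1$ covers $\Rep\SU_q(2)$ for $0<|q|\leq1$ and $\Rep\SO_q(3)$. By the fusion rules in \cite{Ban1,Ban2}, it also covers $\Rep O_F^+$ for every free orthogonal quantum group, with $F$ of size at least $2$, and $\Rep S_N^+$ for $N\geq4$. The case $r=2$ covers the $q$-deformations of $\SU(3)$, $\mathrm{Sp}(2)$ and $G_2$ for $0<q\leq1$.
\end{eg}

\begin{eg}\label{eg:SUN}
The fusion ring of $\SU_q(N)$ is the polynomial ring on the fundamental representations $X_1,\dots,X_{N-1}$. We check that they form a commuting family. For $q=1$ the usual flips suffice, so let $0<q<1$.

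The quantum affine algebra $U_q'(\widehat{\mathfrak{sl}}_N)$ is a Hopf $*$-algebra containing $U_q(\mathfrak{sl}_N)$. For $z\in\bC^\times$, the representation $X_i$ extends to its fundamental module $X_i(z)$. This module has an orthonormal basis indexed by the $i$-element subsets of $\bZ/N\bZ$. The Chevalley generators $E_j$ and $F_j$ move an element between the positions $j$ and $j+1$, with extra factors $z$ and $z^{-1}$ when $j=0$. Hence $X_i(z)$ is a $*$-representation when $|z|=1$.

We use the following standard fact \cite{AK}, \cite[Chapter 12]{CP}. For $(z_1,\dots,z_{N-1})$ outside a proper algebraic subset of $(\bC^\times)^{N-1}$, every tensor product of distinct modules $X_i(z_i)$ is irreducible, and its isomorphism class does not depend on the order of the factors. The torus $\bT^{N-1}$ is Zariski dense, so we can choose such parameters with $|z_i|=1$.

Let $c_{ij}$ be the isomorphism $X_i(z_i)\otimes X_j(z_j)\to X_j(z_j)\otimes X_i(z_i)$ that matches the tensor products of the highest weight unit vectors. It is unitary by Schur's lemma. The two sides of the Yang--Baxter equation are intertwiners between irreducible modules, and they agree on the tensor product of the highest weight vectors. Hence they are equal. This completes the proof of Theorem~\ref{main:2}.
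\end{eg}

\section{The set of indices}\label{sec:index}

Recall from \cite{Wat} that a \emph{quasi-basis} for a conditional expectation $\bE\colon B\to A$ is a finite family $(x_j)$ with $b=\sum_jx_j\bE(x_j^*b)$ for all $b\in B$. The index of $\bE$ is $\sum_jx_jx_j^*$. Tensoring an inclusion with a unital simple C*-algebra preserves the index. By slicing, it also preserves irreducibility. So the last assertion of Theorem~\ref{main:1} follows from the first.

\subsection{Indices at least four}
Applied to $\SU_q(2)$, Theorem~\ref{thm:action} gives inclusions $\cZ\subset\bM_2(\cZ)$. To obtain endomorphisms, we impose the relation $[X]^2=4$ in place of $[X]=2$.

\begin{thm}\label{thm:large}
For every real $d\geq4$, there is an irreducible unital $*$-endomorphism of $\cZ$ with index $d$ and the Temperley--Lieb--Jones standard invariant.
\end{thm}

\begin{proof}
Choose $0<q\leq1$ with $q+q^{-1}=\sqrt d$. Let $X$ be the fundamental object of $\cC:=\Rep\SU_q(2)$, and put $x:=[X]$. Let $\cC^+=\Rep\SO_q(3)$ be the even part of $\cC$. The algebra $D:=c_0(\Irr\cC)$ splits by parity as $D^+\oplus D^-$. The $\cC$-equivariant correspondence $L:=\lambda(X\otimes X)$ splits accordingly as $L^+\oplus L^-$. Thus
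\[
\cO:=\cO(D,L,4)=\cO^+\oplus\cO^-,\qquad\cO^\pm:=\cO(D^\pm,L^\pm,4).
\]

The fusion rules show that $L^+$ and $L^-$ are minimal. We have $\K_0(D^+)=\bZ[x^2]$ and $\K_0(D^-)=x\bZ[x^2]$, and $L_*$ is multiplication by $x^2$. The trace $\tau$ that assigns to $e_Y$ the Hilbert space dimension of $Y$ satisfies $\tau^L=4\tau$. By Proposition~\ref{prop:step}, the algebras $\cO^+$ and $\cO^-$ satisfy the hypotheses of Lemma~\ref{lem:recognize}, with generators $[e_\one]$ and $[e_X]$ respectively. For
\[
A:=e_\one\cO^+e_\one,\qquad B:=e_X\cO^-e_X,
\]
we conclude that $A\otimes\cZ\cong\cZ\cong B\otimes\cZ$.

Let $\alpha$ be the $\cC$-action on $\cO$ obtained from $\rho$ by Lemma~\ref{lem:equiv}. Its restriction to an action of $\cC^+$ on $\cO^+$ is outer by Proposition~\ref{prop:outer} (1). The correspondence $\alpha(X)$ is the direct sum of an $(\cO^+,\cO^-)$-correspondence $M$ and an $(\cO^-,\cO^+)$-correspondence $\overline M$. A standard solution of the conjugate equations for $X$ gives a solution $(R,\overline R)$ for $M$ and $\overline M$, with $R^*R=\sqrt d\,1$ and $\overline R^*\overline R=\sqrt d\,1$.

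As a right module, $e_\one M=e_\one\rho(X)\otimes_D\cO\cong e_X\cO^-$. The left action thus defines a unital embedding $\iota\colon A\to B$. Under the Morita equivalences with the two corners, $M$ becomes the $(A,B)$-correspondence $B$ given by $\iota$. So $\iota(A)'\cap B$ is the algebra of bimodule endomorphisms of $M$. By Frobenius reciprocity and the outerness of $\cC^+$,
\[
\iota(A)'\cap B\cong\Hom(\cO^+,M\otimes\overline M)\cong\Hom_\cC(\one,X\otimes X)=\bC.
\]
The same argument identifies the endomorphism algebras of the alternating tensor products of $M$ and $\overline M$ with the Temperley--Lieb algebras $\Hom_\cC(X^{\otimes k},X^{\otimes k})$. This determines the standard invariant.

Finally, $(R,\overline R)$ defines a conditional expectation $B\to\iota(A)$ of index $\|R\|^2\|\overline R\|^2=d$; see \cite[Lemma 1.26]{KW} and \cite[Theorems 4.4, 4.13]{KPW}. The map $\iota\otimes\id_\cZ$ is the required endomorphism.
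\end{proof}

\subsection{Restrictions below four}

\begin{prop}\label{prop:small}
Let $A\subset B$ be a unital inclusion with $A\cong B\cong\cZ$, and let $\bE\colon B\to A$ be a conditional expectation of finite index $d$. Let $m$ be the rank of the free right $A$-module $B$, and let $\mathcal N\subset\mathcal M$ be the weak closures in the tracial representation of $B$.
\begin{enumerate}
\item If $\mathcal N'\cap\mathcal M=\bC$, then $d=m$.
\item If $d<4$, then $\mathcal N'\cap\mathcal M=\bC$ and $d\in\{1,3\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\tau$ be the tracial state of $B$ and $(x_j)$ a quasi-basis. The quasi-basis is a frame of the Hilbert $A$-module $B$, which is free by (Z1). By uniqueness of the trace, the restriction of $\Tr^B_{\tau|_A}$ to $B$ equals $m\tau$. Compressing by the projection onto the submodule $A$ gives $\tau\circ\bE\leq m\tau$. Hence $\bE$ is continuous for the trace $2$-norm. It extends to a normal conditional expectation between the factors $\mathcal M$ and $\mathcal N$, with the same quasi-basis and index.

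(1) In the irreducible case this is the only normal conditional expectation, so it preserves $\tau$. Therefore $d=\sum_j\tau(x_jx_j^*)=\sum_j\tau(\bE(x_j^*x_j))=m$.

(2) By the local index formula, every normal conditional expectation for a reducible inclusion of factors has index at least $4$ \cite{Jon,Kos}. So $\mathcal N'\cap\mathcal M=\bC$, and $d=m\in\{1,2,3\}$.

Suppose that $d=2$. By Goldman's theorem (see \cite{Jon}), $\beta:=2\bE-\id$ is an automorphism of $\mathcal M$, and it preserves $B$. The Hilbert $A$-module $\ker\bE\subset B$ is free of rank $m-1=1$. Hence there is $u\in B$ with $\beta(u)=-u$ and $\bE(u^*u)=1$. Since $u^*u$ is fixed by $\beta$, we have $u^*u=1$. As $B$ is finite, $u$ is unitary.

We finish with a determinant argument, as in \cite{EGP,Izu}. The unitary group of $\cZ$ is connected, and $\tau(\K_0(\cZ))=\bZ$. So the de la Harpe--Skandalis determinant \cite{HS} is a homomorphism $\Delta$ from the unitary group of $B$ to $\bR/\bZ$. It is invariant under automorphisms, and $\Delta(-1)=\frac12$. This contradicts $\beta(u)=-u$.
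\end{proof}

\begin{rem}\label{rem:weak}
For the inclusions of Theorem~\ref{thm:large}, the relation $x^2=4$ gives $m=4$. By Proposition~\ref{prop:small} (1), their weak closures are reducible whenever $d>4$.
\end{rem}

\subsection{The index three}
Let $G$ be the symmetric group on three letters, $H$ a subgroup of order $2$, and $N$ the normal subgroup of order $3$.

\begin{lem}\label{lem:P}
There is a unital separable nuclear $G$-C*-algebra $P$ with the following properties.
\begin{enumerate}
\item $P$ has a separating sequence of unital $*$-homomorphisms into $\bM_{6^\infty}$.
\item For $\Gamma\in\{G,H\}$, the crossed product $P\rtimes\Gamma$ satisfies the UCT, $\K_1^\Gamma(P)=0$, and $\K_0^\Gamma(P)$ is infinite cyclic with generator $[1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U_2$ and $U_3$ be the infinite tensor powers of $\cL(\ell^2(G/N))$ and $\cL(\ell^2(G/H))$, with the actions by conjugation. Put $U:=U_2\otimes U_3\cong\bM_{6^\infty}$. Let $G$ act on $\bT$ as the dihedral group, and identify $G/H$ with the orbit formed by the cube roots of unity. Set
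\[
P_0:=C(G/N)\otimes U_3,\qquad P_1:=U_2\otimes C(\bT).
\]
We embed $C(G/N)$ and $C(G/H)$ as the diagonals of the first factors of $U_2$ and $U_3$. Together with the restriction $C(\bT)\to C(G/H)$, this gives unital equivariant $*$-homomorphisms $\kappa_i\colon P_i\to U$. Define
\[
P:=\{(a_0,f,a_1)\in P_0\oplus C([0,1],U)\oplus P_1\mid f(0)=\kappa_0(a_0),\ f(1)=\kappa_1(a_1)\}.
\]
The map $\kappa_0$ is injective. So evaluations of $f$ and of $a_1$ at dense sequences of points prove (1). The algebras $P$ and $P\rtimes\Gamma$ are extensions of inductive limits of type I algebras. They are therefore nuclear and satisfy the UCT.

We compute the equivariant K-groups of the three pieces, normalizing so that $[1]=1$. Since $\ell^2(G/N)\otimes\ell^2(G/H)$ is the regular representation of $G$, we have $\K_*^\Gamma(U)=(\bZ[\frac16],0)$.

By induction of actions, $\K_*^G(P_0)=\K_*^N(U_3)$ and $\K_*^H(P_0)=\K_*(U_3)$. Both are $(\bZ[\frac13],0)$, because $\ell^2(G/H)$ restricts to the regular representation of $N$.

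Finally, $\K_*^\Gamma(P_1)$ is the inductive limit of $\K^*_\Gamma(\bT)$ under multiplication by $[\ell^2(G/N)]$. This multiplication is restriction to the index two subgroup $\Gamma\cap N$, followed by induction. Composing the two maps in the other order does not change the limit. So $\K_*^\Gamma(P_1)$ is the limit of $\K^*_{\Gamma\cap N}(\bT)$ under $1+s$, where $s$ is induced by a reflection. The group $\Gamma\cap N$ acts freely on $\bT$, and the quotient is a circle. On its K-theory, $s=1$ in degree $0$ and $s=-1$ in degree $1$. Hence $\K_*^\Gamma(P_1)=(\bZ[\frac12],0)$.

The Mayer--Vietoris sequence identifies $\K_0^\Gamma(P)$ and $\K_1^\Gamma(P)$ with the kernel and the cokernel of the difference map $\bZ[\frac13]\oplus\bZ[\frac12]\to\bZ[\frac16]$. This map is surjective, and its kernel is generated by $(1,1)$.
\end{proof}

\begin{thm}\label{thm:three}
There is an irreducible unital $*$-endomorphism of $\cZ$ with index $3$.
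\end{thm}

\begin{proof}
Take $P$ from Lemma~\ref{lem:P}. Iterating the isomorphism $\cH_t\cong\bC^6\otimes\cH_{t/6}$ from (Z1) gives a unital embedding of $\bM_{6^\infty}$ into $\cL(\cH_t)$. Its image meets $\cK(\cH_t)$ trivially, since $\bM_{6^\infty}$ is simple and $1\notin\cK(\cH_t)$. Put $\cH:=\bigoplus_{j\geq1}\cH_{2^{-j}/6}$, so that $\dim\cH=\frac16$. By Lemma~\ref{lem:P} (1), there is a unital $*$-homomorphism $\psi_0\colon P\to\cL(\cH)$ with $\psi_0^{-1}(\cK(\cH))=0$.

Let $(\psi,w)$ be the regular covariant representation on $\cH':=\bigoplus_{g\in G}\cH$. Thus $\psi(a)=\bigoplus_g\psi_0(g^{-1}(a))$, and $w_k$ moves the $g$-th summand to the $kg$-th. We have $\dim\cH'=1$. The group $G$ acts on $F_\psi=P\boxtimes\cH'\boxtimes\cZ_\infty$ through its actions on $P$ and $\cH'$. It therefore acts on $T:=\cO_{F_\psi}$.

Let $\Gamma\in\{G,H\}$, and write $u_k$ for the canonical unitaries in its crossed products. By \cite{HN}, $T\rtimes\Gamma$ is the Cuntz--Pimsner algebra of the correspondence
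\[
F_\psi\rtimes\Gamma=(P\rtimes\Gamma)\boxtimes\cH'\boxtimes\cZ_\infty,
\]
on which $u_k$ acts from the left as $u_k\otimes w_k\otimes1$. Choose a map $\gamma\colon G\to\Gamma$ with $\gamma(kg)=k\gamma(g)$ for $k\in\Gamma$. Let $W$ be the unitary that acts as $u_{\gamma(g)}\otimes1\otimes1$ on the $g$-th summand. It commutes with the left action of $P_\infty$, and
\[
W^*(u_k\otimes w_k\otimes1)W=1\otimes w_k\otimes1.
\]
Hence $F_\psi\rtimes\Gamma\cong F_{\psi\rtimes w}$, where $\psi\rtimes w\colon P\rtimes\Gamma\to\cL(\cH')$ is the integrated representation. The latter contains the regular representation of $P\rtimes\Gamma$ associated with $\psi_0$, so it is injective modulo $\cK(\cH')$.

By Lemma~\ref{lem:toeplitz}, $T\rtimes\Gamma$ is simple and nuclear, satisfies the UCT, has a unique tracial state, and has the K-theory of $P\rtimes\Gamma$. The fixed point algebra $T^\Gamma$ is its corner by the projection $p_\Gamma:=|\Gamma|^{-1}\sum_ku_k$. The class $[p_\Gamma]$ corresponds to the generator $[1]\in\K_0^\Gamma(P)$. So (Z2) gives
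\[
T^G\otimes\cZ\cong\cZ\cong T^H\otimes\cZ.
\]

It remains to compute the index. Since $p_G$ is full in $T\rtimes G$, there are finitely many $x_j\in T$ with $\sum_jx_jp_Gx_j^*=1$. Equivalently, $\sum_jx_jg(x_j^*)=6\delta_{g,1}$ for $g\in G$. Let $\bE_\Gamma\colon T\to T^\Gamma$ be the averaging expectation. Then $(x_j)$ is a quasi-basis for $\bE_G$, and so $(\bE_H(x_j))$ is a quasi-basis for $\bE_G|_{T^H}$. The index of this restriction is
\[
\sum_j\bE_H(x_j)\bE_H(x_j)^*=\frac14\sum_{h,h'\in H}h\Bigl(\sum_jx_j\,h^{-1}h'(x_j^*)\Bigr)=\frac14\cdot2\cdot6=3.
\]
The inclusion $T^G\otimes\cZ\subset T^H\otimes\cZ$ is irreducible by Proposition~\ref{prop:small} (2).
\end{proof}

The identity endomorphism has index $1$. With Theorem~\ref{thm:large}, Proposition~\ref{prop:small} and Theorem~\ref{thm:three}, this proves Theorem~\ref{main:1}.

\end{document}
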